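# The K-energy is comparable to relative entropy: a two-sided form of Tian's properness conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Darvas–Rubinstein and their successors proved that the existence of a canonical Kähler metric makes the K-energy coercive modulo automorphisms, up to an additive constant. We remove this constant and determine the K-energy up to a bounded factor: it is comparable to the relative entropy from the orbit of the canonical metric. This holds for cscK metrics, for weighted cscK metrics (including extremal metrics and Kähler–Ricci solitons), and for Kähler–Einstein metrics on klt log Fano pairs. Consequences include stability estimates with the optimal exponent, Tian's Moser–Trudinger inequality without additive constant, and a global Łojasiewicz inequality on cscK surfaces.

## 1. Introduction

### 1.1 Previous results

Let $M$ be the K-energy of a Kähler class on $X$, let $J$ be Aubin's functional, and let $G=\mathrm{Aut}_0(X)$. For a functional $F$ on potentials, put $F_G(u)=\inf_{g\in G}F(g.u)$.

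Following Tian [T] and Phong–Song–Sturm–Weinkove [PSSW], Darvas and Rubinstein [DR] proved that a Fano manifold is Kähler–Einstein if and only if $M$ is $G$-invariant and
$$M\ge \delta J_G-C\qquad\text{for some }\delta,C>0. \tag{1}$$
One may replace $J$ by the Finsler distance $d_1$. They also treated the Ding functional, solitons and edge metrics.

The equivalence was extended to log Fano pairs by Darvas [D2], and to cscK metrics by Berman–Darvas–Lu [BDL2] and Chen–Cheng [CC]. Apostolov–Jubert–Lahdili [AJL] proved coercivity for weighted cscK metrics.

Because of the constant $C$, inequality (1) says nothing near the minimum. Minimizing sequences are known to converge modulo $G$ [DR, §3], but the argument gives no rate. Positivity of the Hessian does not suffice either, since potentials of small K-energy need not be $C^2$-close to a minimizer.

The constant is trivially unnecessary when the non-entropy part of $M$ is nonnegative, as for Kähler–Einstein metrics of nonpositive curvature. Otherwise, the constant-free results I know are in complex dimension one:

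- the improved Onofri inequality of Chang–Yang [CY];
- the stability of the logarithmic Hardy–Littlewood–Sobolev inequality, initiated by Carlen–Figalli [CF];
- the sharp inequality $M\ge J_G$ on $\mathbb P^1$ of Andreasson–Berman–Svensson (see [ABS, §1]).

### 1.2 Setting

Write $n=\dim X$, $\omega_u=\omega+i\partial\bar\partial u$ and $V=\int\omega^n$. We work in either of two settings.

**(A)** $X$ is a compact connected Kähler manifold, and $T$ is a compact torus, possibly trivial, in its reduced automorphism group. The $T$-invariant metric $\omega$ is $(v,w)$-cscK in the sense of Lahdili [L1], for smooth weights $v>0$ and $w$ on the moment polytope. This means that $\omega$ is a critical point of the weighted K-energy $M$.

Potentials and test functions are taken $T$-invariant, and $m_u$ is the normalized moment map of $\omega_u$. Set $\mu_u=v(m_u)\omega_u^n$, with the weights scaled so that $\mu_u$ has mass one. Let $G$ be the identity component of the centralizer of $T$ in $\mathrm{Aut}(X)$, and let $\Omega=X$.

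The cscK case is $T=1$, $v=1/V$. Extremal metrics and Kähler–Ricci solitons are also special cases.

**(B)** $(X,\Gamma)$ is a klt log Fano pair with $\Gamma\ge0$, and $\omega$ is a Kähler–Einstein metric in the sense of [BBEGZ]. It has continuous potentials. It is smooth, with $\mathrm{Ric}\,\omega=\omega$, on $\Omega=X_{\rm reg}\setminus\operatorname{supp}\Gamma$. Set $v=1/V$, $\mu_u=\omega_u^n/V$ and $G=\mathrm{Aut}_0(X,\Gamma)$.

In both settings, $\mathcal E$ is the space of finite energy potentials, $g.u$ is a potential of $g^*\omega_u$, and $\mu=\mu_0$. We normalize $M(0)=0$. Let $E$ be the primitive of $u\mapsto\mu_u$ with $E(0)=0$. Define
$$H(u)=\int\log\frac{\mu_u}{\mu}\,\mu_u\in[0,\infty],\qquad J(u)=\int u\,\mu-E(u).$$
In (B), the Ding functional is $D(u)=-E(u)-\log\int e^{-u}\mu$.

Finally, $d_p(u)$ denotes the $L^p$ Finsler distance from $0$ to $u$, where $u$ is normalized to have zero unweighted Aubin–Mabuchi energy.

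### 1.3 New results

**Theorem 1.** *In both settings there is $C\ge1$ such that, for all $u\in\mathcal E$,*
$$\boxed{\;C^{-1}H_G(u)\le M(u)\le C\,H_G(u).\;}$$
*Moreover $J\le CH$, so (1) holds with additive constant zero. In setting (B) we also have*
$$C^{-1}J_G(u)\le D(u)\le J_G(u).$$

Since the bounds are two-sided, they can be improved only in the value of $C$.

Call $u$ *regular* if it is bounded and $\omega_u$ is a smooth Kähler form on $\Omega$.

**Corollary 2 (stability).** *There is $c>0$ such that $M\ge c\min(d_{1,G}^2,d_{1,G})$ on $\mathcal E$. In (B) the same holds for $D$. For regular $u$, the K-energy also controls the metric tensor:*
$$M(u)\ge c\,\inf_{g\in G}\Big(\int_\Omega|g^*\omega_u-\omega|_\omega\,\omega^n\Big)^2 .$$

The exponent 2 cannot be lowered. Indeed, if $G$ is trivial and $u=t\psi$ with $\psi\in C_c^\infty(\Omega)$ nonconstant, then $M(u)=O(t^2)$, while both distances have order $|t|$.

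**Corollary 3 (Tian's Moser–Trudinger inequality without constant).** *Let $(X,\omega)$ be a Fano manifold with $\mathrm{Ric}\,\omega=\omega$. There is $\delta>0$ such that every Kähler potential $u$ that is $L^2$-orthogonal to the constants and to $\ker(\Delta+1)$ satisfies*
$$\log\int e^{-u}\mu\le(1-\delta)J(u),\qquad M(u)\ge\delta H(u).$$

**Corollary 4.** *Let $\omega$ be a smooth cscK metric, $n\ge2$ and $p=n/(n-1)$. Then $M\ge c\min(d_{p,G}^2,d_{p,G})$ on Kähler potentials. If $n=2$, every Kähler potential satisfies*
$$\int (S(\omega_u)-\bar S)^2\mu_u\ \ge\ c\min(M(u),1).$$
*Hence, when $n=2$, $M$ decays exponentially along every immortal Calabi flow in $[\omega]$, at a rate independent of the initial metric.*

The constants come from a compactness argument and are not explicit. Singular cscK metrics outside setting (B) are not treated.

The proof follows the local-to-global scheme of Bianchi–Egnell [BE], and its global step is the geodesic argument of [DR]. The main new ingredient is Proposition 8. It gives a second-order lower expansion of $M$ under an entropy bound alone, with no pointwise control of the potentials.

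## 2. Quoted results

The letters $c,C$ denote positive constants independent of the potentials, and $a\asymp b$ means $ca\le b\le Ca$. We write $\|\cdot\|$ for the $L^2(\mu)$ norm, $\Delta u=g^{a\bar b}u_{a\bar b}$ and $|\partial u|^2=g^{a\bar b}u_au_{\bar b}$. Put
$$I(u,u')=\int(u-u')(\mu_{u'}-\mu_u),\qquad J(u,u')=E(u)-E(u')-\int(u-u')\mu_u .$$
Thus $J(u)=J(0,u)$, and we set $I(u)=I(0,u)$.

**(K1)** The functionals $I(\cdot,\cdot)$ and $J(\cdot,\cdot)$ are nonnegative, $d_1$-continuous, and invariant under the diagonal action of $G$. They satisfy
$$J(u,u')\asymp I(u,u'),\qquad I(u,u'')\le C\big(I(u,u')+I(u',u'')\big).$$
See [BBEGZ, §1], and [HL; AJL, §6] for the weighted extensions. The weighted functionals are comparable to the unweighted ones by (4) below.

**(K2)** Normalized potentials are joined by normalized finite energy geodesics. These are $d_1$-geodesics, and $G$ acts on normalized potentials by $d_1$-isometries. One has
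$$d_p(u,u')^p\asymp\int|u-u'|^p(\omega_u^n+\omega_{u'}^n).$$
See [D1, D2, DR]. In (B) we use only $p=1$.

**(K3)** We have $M=H+R$ with $R$ $d_1$-continuous.

- In (A), $M$ is the largest lower semicontinuous extension from regular potentials, and it is convex along finite energy geodesics. See [AJL, Theorem 6.1], which builds on [BB, BDL1, L2].
- In (B), $R(u)=-J(u,0)$ and $M\ge D\ge0$. Both $M$ and $D$ vanish at every Kähler–Einstein metric, and $D$ is convex along finite energy geodesics [Be, BBEGZ, D2].

These functionals are $G$-invariant. Indeed, the cocycle property gives $M(g.u)=M(u)+M(g.0)$, and $M(g.0)=0$ because the connected orbit $G.0$ consists of critical points (of minimizers in (B)). The same argument applies to $D$.

**(K4)** There is $\alpha>0$ such that every $u\in\mathcal E$ with $\int u\,\mu=0$ satisfies $0\le\sup u\le C$ and $\int e^{-\alpha u}\mu\le C$. If in addition $I(u)\le\Lambda$, then $\int e^{s|u|}\mu\le C(s,\Lambda)$ for every $s>0$. This is uniform Skoda integrability [BBEGZ, §1].

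**(K5)** In (B), let $f\in L^2(\mu)$ be a probability density. The equation $\mu_u=f\mu$ has a bounded solution, whose oscillation is bounded in terms of $\|f\|$ [EGZ]. If $f$ is smooth, positive, and constant outside a compact subset of $\Omega$, the solution is regular [BBEGZ, Appendix B].

**(K6)** Regular potentials are $d_1$-dense. If $H(u)<\infty$, there are regular $u_k\to u$ with $H(u_k)\to H(u)$.

In (A) this follows from (K3). In (B), truncate and smooth the density of $\mu_u$ to obtain densities as in (K5) that converge in $L^1$ and in entropy. The suitably normalized solutions converge in $d_1$ by [BBEGZ, Theorem 2.17].

In both settings the densities of $\mu_{u_k}$ are uniformly integrable. Hence $\int\psi\,\mu_{u_k}\to\int\psi\,\mu_u$ for every bounded measurable $\psi$.

We also use two elementary inequalities. If $\mu_u=f\mu$ and $\phi$ is bounded, then
$$\|\sqrt f-1\|^2\le H(u), \tag{2}$$
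$$\int\phi(f-1)\mu\le H(u)+\int(e^\phi-1-\phi)\mu\le H(u)+\tfrac12\int\phi^2e^{|\phi|}\mu. \tag{3}$$
They follow from $(\sqrt f-1)^2\le f\log f-f+1$ and $\phi f\le f\log f-f+e^\phi$.

## 3. Three lemmas

For regular $u$, define forms on $\Omega$ by
$$\Sigma_u=\sum_{k=0}^{n-1}\omega^k\wedge\omega_u^{n-1-k},\qquad A_u=n\int_0^1v(m_{tu})\,\omega_{tu}^{n-1}\,dt .$$
Then $A_u\asymp\Sigma_u$ as positive forms, and $i\partial\psi\wedge\bar\partial\psi\wedge A_0=|\partial\psi|^2\mu$.

For any smooth weight $a$ (constant in (B)), integration by parts gives the standard formula
$$\frac d{dt}\int\psi\,a(m_{tu})\,\omega_{tu}^n=-n\operatorname{Re}\int a(m_{tu})\,i\partial\psi\wedge\bar\partial u\wedge\omega_{tu}^{n-1}. \tag{4}$$
We use it for $\psi\in C_c^\infty(\Omega)$ and for $\psi=u$. In (B) it is justified by Bedford–Taylor theory on a resolution, since products involving bounded potentials put no mass on analytic sets. Integrating in $t$ gives
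$$\int\psi(\mu_u-\mu)=-\operatorname{Re}\int i\partial\psi\wedge\bar\partial u\wedge A_u,\qquad I(u)=\int i\partial u\wedge\bar\partial u\wedge A_u\ge c\|\partial u\|^2. \tag{5}$$

**Lemma 5.** *For regular $u$ there is a real $(n-1,n-1)$-form $\Theta_u$ on $\Omega$ such that*
$$R(u)=\int i\partial u\wedge\bar\partial u\wedge\Theta_u,\qquad -CA_u\le\Theta_u\le CA_u .$$
*At each point $x$, the forms $A_u(x)$ and $\Theta_u(x)$ are continuous functions of $(du(x),\omega_u(x))$. Moreover,*
$$|R|\le CI\quad\text{on }\mathcal E. \tag{6}$$

*Proof.* In (B), formula (4) shows that we may take $\Theta_u=-\frac nV\int_0^1t\,\omega_{tu}^{n-1}dt$.

In (A), the weighted Chen–Tian formula [L1, Theorem 5], with reference measure $\mu$, has the form
$$\frac d{dt}R(tu)=\int u\,a(m_{tu})\,\omega_{tu}^n+\frac{\partial}{\partial s}\Big|_{s=0}\int u\,v(m_{tu}+sm_\chi)(\omega_{tu}+s\chi)^n .$$
Here $a$ is a constant multiple of $w$, the form $\chi$ is $-\mathrm{Ric}\,\omega+i\partial\bar\partial\log v(m_0)$, and $m_\chi$ is a moment map of $\chi$.

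Apply (4) to $\omega$ and to $\omega+s\chi$, and differentiate in $s$. This gives
$$\frac{d^2}{dt^2}R(tu)=\int i\partial u\wedge\bar\partial u\wedge\Big[a_1(x,m_{tu})\,\omega_{tu}^{n-1}+a_2(m_{tu})\,\chi\wedge\omega_{tu}^{n-2}\Big]$$
for fixed smooth bounded functions $a_1,a_2$. The last term is absent if $n=1$.

Both $M$ and $H$ are critical at $0$, so $R$ is too. By Taylor's formula we may take $\Theta_u=\int_0^1(1-t)[\cdots]\,dt$. The bound on $\Theta_u$ follows from $-C\omega\le\chi\le C\omega$. Continuity holds because $m_u-m_0$ is linear in $du$.

In both settings, (6) follows for regular $u$ from (5), and in general by density. ∎

The next lemma sharpens an estimate of Guo–Song–Sturm [GSS], which also rests on the arithmetic–geometric mean inequality. Their bound uses total variation; we need the Hellinger distance to get the optimal exponent.

**Lemma 6.** *For regular $u$,*
$$\Big(\int_\Omega|\omega_u-\omega|_\omega\,\omega^n\Big)^2\le C\big(H(u)+I(u)\big).$$

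*Proof.* Let $\lambda_i$ be the eigenvalues of $\omega_u$ with respect to $\omega$. Put $F=\prod\lambda_i$ and $\nu=\omega^n/V$. Then $\int\sum\lambda_i\,\nu=n$ and $\int F\nu=1$. Since $\sum\sqrt{\lambda_i}\ge nF^{1/(2n)}$,
$$\int\sum_i(\sqrt{\lambda_i}-1)^2\nu\le2n\int\Big(1-F^{1/(2n)}+\frac{F-1}{2n}\Big)\nu\le C\int(\sqrt F-1)^2\nu .$$
The last step holds because the middle integrand vanishes to second order at $F=1$ and grows linearly.

Also $\int\sum(\sqrt{\lambda_i}+1)^2\nu\le4n$. So Cauchy–Schwarz gives
$$\Big(\int\sum_i|\lambda_i-1|\,\nu\Big)^2\le C\int(\sqrt F-1)^2\nu.$$

If $\mu_u=f\mu$, then $F=f\,v(m_0)/v(m_u)$. Hence $|\sqrt F-1|\le C|\sqrt f-1|+C|\partial u|$. Now use (2) and (5). ∎

Let $W$ be the Sobolev space of real functions on $\Omega$ with finite norm $\|\xi\|_W^2=\|\xi\|^2+\|\partial\xi\|^2$. Sobolev inequalities on singular Kähler spaces are due to Guo–Phong–Song–Sturm [GPSS]. We include a short proof of the case we need.

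**Lemma 7.** *The space $C_c^\infty(\Omega)$ is dense in $W$. The space $W$ embeds continuously in $L^q(\mu)$ for some $q>2$, and compactly in $L^2(\mu)$. If $\xi\in W$ and $\int\xi\,\mu=0$, then $\|\xi\|\le C\|\partial\xi\|$.*

*Proof.* Only (B) needs an argument.

*Density.* Take a quasi-psh function $\sigma\le0$ that is smooth on $\Omega$ and has logarithmic poles exactly along $X\setminus\Omega$. Integration by parts gives $\|\partial\max(\sigma,-2k)\|^2\le Ck$.

Fix a smooth function $0\le\zeta\le1$ with $\zeta=0$ on $(-\infty,-2]$ and $\zeta=1$ on $[-1,\infty)$. The functions $\zeta(\sigma/k)$ lie in $C_c^\infty(\Omega)$, tend to $1$, and have Dirichlet energy $O(1/k)$. Density follows by truncating, multiplying by these cutoffs, and mollifying.

*Sobolev inequality.* Let $0\le h\in C_c^\infty(\Omega)$ with $\int h^{2n}\mu\le1$. By (K5) there is a regular $\phi$ with
$$\mu_\phi=a(1+h^n)\mu,\qquad a\in[\tfrac12,1],\qquad 0\le\phi\le\kappa,$$
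where $\kappa>0$ is independent of $h$. The arithmetic–geometric mean inequality gives $n+\Delta\phi\ge h/2$.

Put $y=2\kappa-\phi$. For $\xi\in C_c^\infty(\Omega)$,
$$\int\Big(\frac h{4\kappa}-\frac n\kappa\Big)\xi^2\mu\le\int\frac{-\Delta y}{y}\,\xi^2\mu=\|\partial\xi\|^2-\Big\|\partial\xi-\frac\xi y\partial y\Big\|^2\le\|\partial\xi\|^2 .$$
Taking the supremum over $h$ proves the embedding with $q=4n/(2n-1)$.

Compactness follows from this embedding and the local Rellich theorem. The Poincaré inequality follows from compactness, since $\Omega$ is connected. ∎

## 4. Second-order expansion under an entropy bound

For $\xi\in W$ and $h\in L^2(\mu)$, write $L\xi=h$ if
$$\int\psi h\,\mu=-\operatorname{Re}\int\langle\partial\psi,\partial\xi\rangle\mu$$
for all $\psi\in C_c^\infty(\Omega)$, or equivalently for all $\psi\in W$. In the unweighted case $L=\Delta$.

Let $\mathcal D$ be the space of $\xi\in W$ with $\int\xi\,\mu=0$ and $L\xi\in L^2(\mu)$. On $\mathcal D$ define
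$$Q(\xi)=\tfrac12\|L\xi\|^2+\int i\partial\xi\wedge\bar\partial\xi\wedge\Theta_0 .$$

**Proposition 8.** *Let $u_j$ be regular potentials such that*
$$\int u_j\,\mu=0,\qquad 0<\varepsilon_j:=I(u_j)^{1/2}\to0,\qquad H(u_j)\le\Lambda\varepsilon_j^2$$
*for some constant $\Lambda$. After passing to a subsequence, there is $\xi\in\mathcal D$ with the following properties.*

1. $\|\partial\xi\|=1$.
2. $\varepsilon_j^{-1}\int\psi(\mu_{u_j}-\mu)\to\int\psi\,L\xi\,\mu$ *for every bounded measurable $\psi$.*
3. $\liminf\varepsilon_j^{-2}H(u_j)\ge\frac12\|L\xi\|^2$.
4. $\liminf\varepsilon_j^{-2}M(u_j)\ge Q(\xi)$.

*Proof.* We pass to subsequences without comment. Write
$$\xi_j=u_j/\varepsilon_j,\qquad \mu_{u_j}=f_j\mu,\qquad h_j=(f_j-1)/\varepsilon_j,\qquad A_j=A_{u_j}.$$
By (5),
$$-\int\xi_jh_j\,\mu=\int i\partial\xi_j\wedge\bar\partial\xi_j\wedge A_j=1. \tag{7}$$
By (5) and Lemma 7, $\xi_j$ is bounded in $W$ and in $L^q$. So it converges to some $\xi$ of mean zero, weakly in $W$ and strongly in $L^2$.

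*Step 1: the densities.* By (2), the functions $k_j=2(\sqrt{f_j}-1)/\varepsilon_j$ are bounded in $L^2$. Let $h$ be their weak limit. Since $h_j=k_j+\varepsilon_jk_j^2/4$, we have
$$\int\psi h_j\,\mu\to\int\psi h\,\mu\qquad\text{for every bounded }\psi.$$
Taking $\phi=\varepsilon_j\psi$ in (3) gives
$$\int\psi h\,\mu-\tfrac12\|\psi\|^2\le\liminf\varepsilon_j^{-2}H(u_j).$$
Letting $\psi\to h$ in $L^2$, we get $\frac12\|h\|^2\le\liminf\varepsilon_j^{-2}H(u_j)$.

*Step 2: no energy is lost.* Fix a bounded $\psi$ and $\lambda>0$. Apply (3) with $\phi=\pm\lambda\varepsilon_j(\xi_j-\psi)$ and divide by $\lambda\varepsilon_j^2$:
$$\Big|\int(\xi_j-\psi)h_j\,\mu\Big|\le\frac\Lambda\lambda+\frac\lambda2\int(\xi_j-\psi)^2e^{\lambda|u_j-\varepsilon_j\psi|}\mu .$$
The last integrand converges in measure to $(\xi-\psi)^2$. By the $L^q$ bound and (K4), it is bounded in $L^{s}$ for some $s>1$. So its integral converges. Using (7) and Step 1, we obtain
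$$\Big|1+\int\psi h\,\mu\Big|\le\frac\Lambda\lambda+\frac\lambda2\|\xi-\psi\|^2 .$$
Let $\psi\to\xi$ in $L^2$, and then let $\lambda\to\infty$. This yields
$$-\int\xi h\,\mu=1. \tag{8}$$

*Step 3: the linearized equation.* We have $du_j\to0$ almost everywhere. By Lemma 6, also $\omega_{u_j}\to\omega$ almost everywhere. Hence $A_j\to A_0$ and $\Theta_{u_j}\to\Theta_0$ almost everywhere.

The positive volume forms $\omega\wedge\Sigma_{u_j}$ converge almost everywhere to $n\omega^n$, and all have mass $nV$. By Scheffé's lemma they converge in $L^1$. Therefore the forms $\omega\wedge A_j$ are uniformly integrable with respect to $\mu$.

By Egorov's theorem, there are compact sets $Y\subset\Omega$, with $\mu(\Omega\setminus Y)$ arbitrarily small, on which $A_j\to A_0$ uniformly. For $\psi\in C_c^\infty(\Omega)$, formula (5) reads
$$\int\psi h_j\,\mu=-\operatorname{Re}\int i\partial\psi\wedge\bar\partial\xi_j\wedge A_j .$$
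The contribution of $Y$ to the right side converges to $-\operatorname{Re}\int_Y\langle\partial\psi,\partial\xi\rangle\mu$. By Cauchy–Schwarz and (7), the contribution of $\Omega\setminus Y$ has absolute value at most
$$C_\psi\Big(\int_{\Omega\setminus Y}\omega\wedge A_j\Big)^{1/2}.$$
This tends to $0$ with $\mu(\Omega\setminus Y)$, uniformly in $j$.

Thus $L\xi=h$. Together with Step 1 and (8), this proves assertions 1–3.

*Step 4: convergence of the energy densities.* For $Y$ as above, (7) gives $\limsup\int_Y|\partial\xi_j|^2\mu\le1=\|\partial\xi\|^2$. By weak convergence,
$$\limsup\int_Y|\partial\xi_j-\partial\xi|^2\mu\le\int_{\Omega\setminus Y}|\partial\xi|^2\mu .$$
Hence $\partial\xi_j\to\partial\xi$ in measure, and we may assume almost everywhere.

The nonnegative forms $i\partial\xi_j\wedge\bar\partial\xi_j\wedge A_j$ now converge almost everywhere to $|\partial\xi|^2\mu$. They and their limit have mass one, so they converge in $L^1$.

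By Lemma 5, a fixed multiple of these forms dominates $\pm\, i\partial\xi_j\wedge\bar\partial\xi_j\wedge\Theta_{u_j}$. Vitali's theorem therefore gives
$$\varepsilon_j^{-2}R(u_j)\to\int i\partial\xi\wedge\bar\partial\xi\wedge\Theta_0 .$$
Adding assertion 3 proves assertion 4. ∎

**Proposition 9.** *We have $I\le CH$ on $\mathcal E$.*

*Proof.* By (K6) it suffices to treat regular potentials. Suppose that $H(u_j)/I(u_j)\to0$, with $\int u_j\,\mu=0$.

Taking $\phi=-\alpha u_j$ in (3) and using (K4) gives $\alpha I(u_j)\le H(u_j)+C$. So $I(u_j)$ is bounded, and $H(u_j)\to0$.

Taking $\phi=-su_j$ with $0<s\le1$ now gives $sI(u_j)\le H(u_j)+Cs^2$. Hence $I(u_j)\to0$.

Proposition 8 then produces $\xi$ with $L\xi=0$ and $\|\partial\xi\|=1$. This contradicts $\|\partial\xi\|^2=-\int\xi\,L\xi\,\mu$. ∎

## 5. The null space of $Q$

The next statement is classical in the smooth case. In the singular case we avoid integrating the Bochner formula across the singular set, by varying the weight in Hörmander's estimate instead.

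**Lemma 10.** *We have $Q\ge0$ on $\mathcal D$, and the null space $\mathcal P$ of $Q$ is finite-dimensional. Each $\xi\in\mathcal P$ is bounded and smooth on $\Omega$. The field $Z=\nabla^{1,0}\xi$ is holomorphic, and $\operatorname{Re}Z$ generates a one-parameter subgroup of $G$.*

*Proof.* Finite-dimensionality follows from the last assertion, because $\xi\mapsto\operatorname{Re}Z$ is linear and injective.

*Setting (A).* For smooth $\xi$ we have $\mu_{t\xi}=(1+tL\xi+O(t^2))\mu$. Hence $M(t\xi)=t^2Q(\xi)+o(t^2)$. The Hessian of $M$ at a critical point is the weighted Lichnerowicz form [L1, Appendix B], so
$$2Q(\xi)=\int|\bar\partial\nabla^{1,0}\xi|^2\mu .$$
Elliptic regularity gives $\mathcal D\subset W^{2,2}$, and the identity extends to $\mathcal D$ by density.

If $Q(\xi)=0$, then $Z$ is holomorphic, and so $\xi$ is smooth. The field $Z$ is $T$-invariant, so its flow lies in $G$.

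*Setting (B).* Here $2Q(\xi)=\|\Delta\xi\|^2-\|\partial\xi\|^2$.

Let $\eta\in C_c^\infty(\Omega)$, and let $s$ be small, of either sign. The volume form $\nu_s=e^{-s\eta}\mu$ defines a metric on $-K_\Omega$ with curvature $\omega_{s\eta}>0$. The quasi-projective manifold $\Omega$ carries a complete Kähler metric. So Demailly's form of Hörmander's theorem [De, Théorème 4.1] gives a function $y$ with
$$\bar\partial y=\bar\partial\xi,\qquad \int|y|^2\nu_s\le\int|\partial\xi|^2_{\omega_{s\eta}}\nu_s.$$

The density of $\mu$ is locally bounded below on $X_{\rm reg}$. Hence the $L^2$ holomorphic function $\xi-y$ extends to $X_{\rm reg}$, and then to $X$ by normality. It is therefore constant, and
$$\int\xi^2\nu_s-\frac{(\int\xi\,\nu_s)^2}{\int\nu_s}\le\int|\partial\xi|^2_{\omega_{s\eta}}\nu_s . \tag{9}$$

At $s=0$ this says $\|\xi\|\le\|\partial\xi\|$. Consequently
$$\|\Delta\xi+\xi\|^2=\|\Delta\xi\|^2-2\|\partial\xi\|^2+\|\xi\|^2\le2Q(\xi).$$
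Thus $Q\ge0$, and $Q(\xi)=0$ implies $\Delta\xi=-\xi$. Such a $\xi$ is smooth on $\Omega$. It is bounded by Moser iteration, using the Sobolev inequality of Lemma 7.

For this $\xi$, equality holds in (9) at $s=0$. So the two sides have the same derivative there, which gives
$$\int\eta_{a\bar b}Z^a\overline{Z^b}\,\mu=\int\eta\,(\xi^2-|\partial\xi|^2)\,\mu .$$
On the other hand, $\mathrm{Ric}\,\omega=\omega$ and $\Delta\xi=-\xi$ give the pointwise Bochner identity
$$\nabla_a\nabla_{\bar b}\big(Z^a\overline{Z^b}\big)=|\bar\partial Z|^2+\xi^2-|\partial\xi|^2 . \tag{10}$$
Therefore $\int\eta|\bar\partial Z|^2\mu=0$ for every $\eta$, and $Z$ is holomorphic on $\Omega$.

It remains to extend $Z$. By Guenancia–Păun [GP, §6], $\omega$ has cone singularities along $\Gamma$ on the log smooth locus of the pair. In particular, near a general point of $\Gamma$ it dominates a smooth Kähler metric. Since $\int|Z|_\omega^2\,\mu<\infty$, the coefficients of $Z$ are locally $L^2$ there, so they extend holomorphically. The remaining set has codimension at least two. By normality, $Z$ extends to $X$ and integrates to automorphisms.

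On $\Omega$, the form $\mathcal L_Z\omega=i\partial\bar\partial\xi$ is real, so $\mathcal L_{\operatorname{Im}Z}\,\omega=0$. Almost every trajectory of $\operatorname{Im}Z$ avoids $\Gamma$, which has real codimension two. Hence the flow of $\operatorname{Im}Z$ preserves $\mu$.

This flow therefore preserves $\operatorname{supp}\Gamma\cap X_{\rm reg}$, which is exactly the set where the density of $\mu$ is not locally bounded. So $\operatorname{Im}Z$ is tangent to $\Gamma$. Since $\Gamma$ is a complex hypersurface, $\operatorname{Re}Z$ is tangent to it too. ∎

## 6. Proof of Theorem 1

Fix a basis $(\psi_a)$ of $\mathcal P$ and put $b(u)=\big(\int\psi_a\,\mu_u\big)_a$.

### Step 1: a local inequality

*There are $r_0,\delta>0$ such that*
$$I(u)<r_0\quad\Longrightarrow\quad M(u)+|b(u)|^2\ge\delta I(u). \tag{11}$$

By (K6) it suffices to treat regular $u$. If the claim fails, there are regular $u_j$ of mean zero with
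$$0<I(u_j)\to0,\qquad M(u_j)+|b(u_j)|^2<I(u_j)/j.$$
By (6), $H(u_j)\le CI(u_j)$. Proposition 8 then gives $\xi\in\mathcal D$ with $\|\partial\xi\|=1$ and
$$Q(\xi)+\sum_a\Big(\int\psi_a\,L\xi\,\mu\Big)^2\le0 .$$
By Lemma 10, $\xi\in\mathcal P$ and $L\xi\perp\mathcal P$. So $\|\partial\xi\|^2=-\int\xi\,L\xi\,\mu=0$, a contradiction.

### Step 2: fixing the gauge

*There is $r>0$ such that*
$$I_G(u)\le r\quad\Longrightarrow\quad M(u)\ge\delta I_G(u). \tag{12}$$

For $\psi\in\mathcal P$, let $\gamma_t\in G$ be the flow of $\operatorname{Re}\nabla^{1,0}\psi$. Then
$$\gamma_t^*\omega=\omega_{\phi_t},\qquad\text{where }\phi_t=\int_0^t\psi\circ\gamma_s\,ds. \tag{13}$$
By (K1), $E(\phi_t)$ lies between $\int\phi_t\,\gamma_t^*\mu$ and $\int\phi_t\,\mu$. Both are $o(t)$ by dominated convergence, because $\psi$ is bounded and has mean zero.

Consider the nonnegative function
$$\Psi(g)=J(g.u,0)=J(u,g^{-1}.0)$$
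on $G$. It is continuous, because $\omega$ has continuous potentials and so $g.0$ depends continuously on $g$ in $C^0(X)/\mathbb R$. Moreover,
$$\Psi(g\gamma_{-t})=J(g.u,\phi_t)=\Psi(g)-E(\phi_t)+\int\phi_t\,\mu_{g.u}=\Psi(g)+t\int\psi\,\mu_{g.u}+o(t).$$

Give $G$ a left-invariant Riemannian metric; it is complete. Ekeland's variational principle provides $g_k\in G$ such that
$$\Psi(g_k)\le\inf\Psi+\tfrac1k,\qquad\Psi(g)\ge\Psi(g_k)-\tfrac1k\operatorname{dist}(g,g_k)\quad\text{for all }g.$$
Taking $g=g_k\gamma_{-t}$ and letting $t\to0$ from both sides shows that $b(g_k.u)\to0$. By (K1), we also have $\limsup I(g_k.u)\le CI_G(u)$.

For $r$ small we may therefore apply (11) to $g_k.u$. Since $M$ is $G$-invariant, letting $k\to\infty$ proves (12).

### Step 3: the local inequality for $D$

*In (B), inequality (12) also holds for $D$, with smaller $r$ and $\delta$.*

Given $u\in\mathcal E$, use (K4) and (K5) to solve
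$$\mu_{u'}=\frac{e^{-u}\mu}{\int e^{-u}\mu}.$$
This is one step of Rubinstein's Ricci iteration. Substituting in the definitions gives
$$D(u)=M(u')+J(u',u)\ge M(u')+cI(u,u').$$

If $I(u,u')\ge I_G(u)$, we are done, since $M\ge0$. Otherwise (K1) gives $I_G(u')\le CI_G(u)$. When $I_G(u)$ is small, (12) then applies to $u'$, and (K1) gives
$$D(u)\ge\delta I_G(u')+cI(u,u')\ge c'I_G(u).$$

### Step 4: from local to global

We first record the comparison
$$cI(u)\le d_1(u)\le C\big(\sqrt{I(u)}+I(u)\big). \tag{14}$$
We may use unweighted quantities and assume that $u$ is regular. The first inequality follows from (K2).

For the second, normalize $\int u\,\mu=0$. Then $\int|u|\mu\le C\sqrt{I(u)}$ by Lemma 7. The comparison principle gives $\mu_u(u>t)\le\mu(u>t)$. Writing $|u|=2u_+-u$, we deduce
$$\int|u|\,\mu_u\le\int|u|\,\mu+I(u).$$
Since $|E(u)|=J(u)\le CI(u)$, (K2) gives (14).

Now let $N=M$ in (A) and $N=D$ in (B). Then $N$ is $G$-invariant, is convex along geodesics, vanishes at $0$, and satisfies (12). We claim that
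$$N\ge cI_G\quad\text{on }\mathcal E. \tag{15}$$

By (14), choose $\rho>0$ such that $d_{1,G}\le\rho$ implies $I_G\le r$. It remains to treat $u$ with $d_{1,G}(u)>\rho$. Moving $u$ in its orbit, we may assume that $\ell:=d_1(u)\le d_{1,G}(u)+\rho/2$.

Let $u_*$ be the point at distance $\rho$ from $0$ on the geodesic from $0$ to $u$. Since $d_{1,G}$ is 1-Lipschitz,
$$\rho\ge d_{1,G}(u_*)\ge d_{1,G}(u)-(\ell-\rho)\ge\rho/2 .$$
By (12) and (14), $N(u_*)\ge c_0$ for some $c_0>0$ independent of $u$. Convexity gives $N(u)\ge c_0\ell/\rho\ge cI_G(u)$, which proves (15).

### Step 5: conclusion

Since $M\ge N$, we have $M\ge cI_G$ in both settings. By (6), for every $g\in G$,
$$H(g.u)\le M(u)+CI(g.u).$$
Taking the infimum over $g$ gives $H_G\le M+CI_G\le C'M$.

Conversely, (6) and Proposition 9 give $M(u)=M(g.u)\le CH(g.u)$ for every $g$. So $M\le CH_G$.

The bound $J\le CH$ is Proposition 9 combined with (K1). In (B), (15) gives $D\ge cJ_G$. Jensen's inequality gives $D\le J$, and hence $D\le J_G$ by invariance. ∎

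## 7. Proofs of the corollaries

**Corollary 2.** The statements about $d_{1,G}$ follow from (14) and (15). For the metric tensor, apply Lemma 6 and Proposition 9 to $g.u$, take the infimum over $g$, and use Theorem 1. ∎

**Corollary 3.** We first show that $J(u)=J_G(u)$, by an argument going back to Bando–Mabuchi [BM].

By Matsushima's theorem and the Cartan decomposition, every metric $g^*\omega$ equals $\omega_{\phi_1}$, with $\phi_t$ as in (13) for some $\psi\in\ker(\Delta+1)$. Also $J(g^{-1}.u)=J(g.0,u)$. So it suffices to show that $k(t)=J(\phi_t,u)$ is minimal at $t=0$.

With respect to $\omega_{\phi_t}$ we have $\Delta\dot\phi_t=-\dot\phi_t$ and $\ddot\phi_t=|\partial\dot\phi_t|^2$. Hence
$$k'(t)=\int(\phi_t-u)\dot\phi_t\,\mu_{\phi_t},$$
and $k'(0)=0$ by orthogonality. Differentiating again and using (10), with $Z=\nabla^{1,0}\psi$,
$$k''(t)=\int\Big(\dot\phi_t^2+(u-\phi_t)\big(\dot\phi_t^2-|\partial\dot\phi_t|^2\big)\Big)\mu_{\phi_t}=\int|Z|^2_{\omega_u}\,\mu_{\phi_t}\ge0 .$$
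Thus $J(u)=J_G(u)$.

Theorem 1 now gives
$$J(u)-\log\int e^{-u}\mu=D(u)\ge\delta J(u).$$
Finally, $H(u)\le M(u)+CJ(u)\le C'M(u)$. ∎

**Corollary 4.** Normalize $\int u\,\mu=0$. Put $\tilde u=u-\sup u-1$ and $E_p=\int|\tilde u|^p\mu_u$. By (K4), $|u-\tilde u|\le C$.

The Moser–Trudinger inequality of Di Nezza–Guedj–Lu [DGL] states that
$$\int\exp\big(cE_p^{-1/n}|\tilde u|^{1+p/n}\big)\mu\le C .$$
For our exponent, $1+p/n=p$ and $1-1/n=1/p$. As in [DGL], the inequality $\phi f\le f\log f+e^\phi$ then gives
$$E_p^{1/p}\le C(H(u)+1).$$
Also $\|u\|_{L^p(\mu)}\le C\sqrt{H(u)}$, by Lemma 7 and Proposition 9, since $p\le2$.

Suppose that $H(u)\le1$. Then $E_p\le C$, so $\int e^{a_0|u|^p}\mu\le C$ for a uniform $a_0>0$. Apply (3) with $\phi=a|u|^p$, where $a>0$ is small and fixed. By Hölder's inequality, Lemma 7 and Proposition 9,
$$a\int|u|^p(\mu_u-\mu)\le H(u)+C\int u^2\,|u|^{2p-2}e^{a|u|^p}\mu\le H(u)+C\|u\|_{L^q}^2\le C'H(u).$$
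So in this case $\int|u|^p(\mu+\mu_u)\le CH(u)^{p/2}$.

Since $|E(u)|\le CH(u)$, (K2) gives in all cases
$$d_p(u)\le C\big(\sqrt{H(u)}+H(u)\big).$$
By Theorem 1, $d_{p,G}\le C(\sqrt M+M)$. This is the first assertion.

Now let $n=2$, so that $p=2$, and write $\mathrm{Ca}(u)=\int(S(\omega_u)-\bar S)^2\mu_u$. Chen's inequality [BB, Corollary 1.2] states that
$$M(u)-M(u')\le\sqrt{\mathrm{Ca}(u)}\;d_2(u,u').$$
Taking $u'\in G.0$ gives $M\le C\sqrt{\mathrm{Ca}}\,(\sqrt M+M)$. Hence $\mathrm{Ca}\ge c\min(M,1)$.

Along the Calabi flow, $\frac d{dt}M=-\mathrm{Ca}$. So $M$ falls below $1$ in finite time, and thereafter decays at least as fast as $e^{-ct}$. ∎
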